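\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mE}{\mathbb{E}}
\newcommand{\Pm}{\mathcal{P}_m}
\newcommand{\En}{\mathcal{E}}
\newcommand{\hth}{\hat\theta}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Admissible covariance estimation and recurrent mixtures of Wishart distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Estimators of a normal covariance matrix have been improved many times since the work of James and Stein, without a workable criterion for recognizing when no further improvement is possible. We give one. An estimator with bounded risk under Stein's loss is admissible if and only if it is the Bayes rule of a possibly improper Wishart mixture whose diffusion on the space of positive definite matrices is recurrent. This is the analogue of Brown's 1971 theorem on the normal mean. We prove it, under entropy loss, for a class of exponential families that also contains every log-concave family. As applications, the reference prior estimator of Yang and Berger is admissible exactly in dimensions one and two, a logarithmic correction of their prior gives an admissible estimator in every dimension, and from dimension three onward no admissible estimator with bounded risk respects changes of units.
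\end{abstract}

\section{Introduction}

The sample covariance matrix has been known to be inadmissible since James and Stein \cite{JS}. Stein's Rietz lecture \cite{Stein75} started a long series of proposals for improving on it, among them \cite{DS,Haff80,Haff91,Takemura} and the reference prior estimator of \cite{YB}. This work compares one estimator with another, and it leaves open which estimators cannot be improved at all. Haff, Kim, Koo and Richards \cite{HKKR} studied continuous mixtures of Wishart distributions, and they presented the estimation of the mixing density as a contribution to Stein's program.

For a normal mean, Brown \cite{Brown71} showed that an estimator with bounded risk is admissible exactly when it is generalized Bayes and a diffusion built from its marginal density is recurrent. Johnstone \cite{J84,J86} obtained counterparts for Poisson means; see \cite{J19} for a survey. For other point estimation problems there are sufficient conditions \cite{BH,Eaton} and heuristic or asymptotic theories \cite{Brown79,Hartigan}. Related results for predictive densities appear in \cite{Komaki06,TM23,TM26}. Recent work treats particular priors for the normal mean \cite{MS,Roshka} and the gamma model \cite{Komaki26}. We know of no earlier characterization by recurrence for a covariance matrix.

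In this paper we show that the admissible covariance estimators with bounded risk correspond exactly to recurrent Wishart mixtures. The result holds for every dimension and every nonsingular Wishart distribution, and it imposes no regularity on the estimator or the prior. The proof extends to a wide class of exponential families, including Gaussian graphical models and the normal model with unknown mean and covariance. Its main ingredient is a Poincar\'e inequality for the \emph{sampling} distribution, uniform in the parameter. That inequality can be integrated against any prior, however irregular.

The paper is arranged as follows. Section \ref{s:wishart} introduces Wishart mixtures and recurrence. Section \ref{s:exp} describes the exponential families that we treat and their geometry. The characterization is stated in Section \ref{s:main} and applied in Section \ref{s:app}. Sections \ref{s:suff} and \ref{s:nec} prove its two directions.

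\section{Wishart mixtures}\label{s:wishart}

Let $\Pm$ be the space of $m\times m$ positive definite symmetric matrices, with the Loewner order $\preceq$. Let $K$ be the orthogonal group and let $|y|$ denote a determinant. The measure $d_*y=|y|^{-(m+1)/2}dy$ and the Riemannian metric $\tr\{(y^{-1}dy)^2\}$ are invariant under the maps $y\mapsto g'yg$ with $g$ nonsingular.

Fix a real number $N>m-1$. We observe a Wishart matrix $Y$ whose density relative to $d_*y$ is $w(\sigma^{-1}y)$, where $\sigma\in\Pm$ and
\[
w(y)=c_{N,m}|y|^{N/2}\exp(-\tfrac12\tr y).
\]
An estimator is a measurable map $\delta:\Pm\to\Pm$, and estimators that agree almost everywhere are identified. Its risk is the expectation of Stein's loss
\begin{equation}\label{e:stein}
\tr(\delta\sigma^{-1})-\log|\delta\sigma^{-1}|-m .
\end{equation}
It is \emph{admissible} if no estimator has a risk that is nowhere larger and somewhere smaller. Since $Y/N$ has constant finite risk, every minimax estimator and every estimator that improves on $Y/N$ has bounded risk.

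A \emph{mixing measure} is a nonzero Borel measure $\pi$ on $\Pm$, possibly of infinite mass, for which the Wishart mixture
\begin{equation}\label{e:mix}
r(y)=\int w(\sigma^{-1}y)\,\pi(d\sigma)
\end{equation}
is finite everywhere. Write $\nabla$ for the gradient with respect to the trace inner product. The generalized Bayes estimator $\delta_\pi$ is given by
\begin{equation}\label{e:bayes}
\delta_\pi(y)^{-1}=\mE(\sigma^{-1}\mid y)=Ny^{-1}-2\nabla\log r(y).
\end{equation}
Thus $\delta_\pi$ determines $r$ up to a constant factor.

The squared length of the Riemannian gradient of a function $G$ is $|DG|^2=\tr\{(y\nabla G)^2\}$, and we put
\[
\En_r(G)=\int|DG|^2\,r\,d_*y .
\]
We call $r$ \emph{recurrent} if there are compactly supported Lipschitz functions $G_j$ with values in $[0,1]$ such that
\begin{equation}\label{e:rec}
G_j=1\text{ on each compact set for all large }j,\qquad \En_r(G_j)\to0 .
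\end{equation}
This is equivalent to recurrence of the diffusion with generator $r^{-1}\operatorname{div}(r\operatorname{grad})$; see \cite{Grig}. Only the definition \eqref{e:rec} is used below.

\section{Exponential families and their Fisher geometry}\label{s:exp}

\subsection{Entropy loss}

Let $\Omega\subset\R^d$ be open and convex, and let $b>0$ be a measurable function on $\Omega$. Let $X$ have the law $P_\theta$ with Lebesgue density
\[
p_\theta(x)=\exp\{\ip\theta x-\psi(\theta)\}\,b(x),\qquad x\in\Omega .
\]
We assume that the natural parameter space $\Theta=\{\psi<\infty\}$ is nonempty and open. Then $\nabla\psi:\Theta\to\Omega$ is a diffeomorphism \cite[Chapter 3]{Brown86}. Its inverse is $\hth=\nabla\phi$, where $\phi$ is the Legendre transform of $\psi$.

An estimator is a measurable map $\delta:\Omega\to\Omega$, regarded as an estimator of the mean $\nabla\psi(\theta)$. Its risk $R(\theta,\delta)$ is computed from the entropy loss
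\[
L(\xi,\theta)=\phi(\xi)+\psi(\theta)-\ip\theta\xi=\mathrm{KL}(P_{\hth(\xi)}\,\|\,P_\theta).
\]
This loss is strictly convex in $\xi$, and
\begin{equation}\label{e:three}
L(\xi',\theta)-L(\xi,\theta)=L(\xi',\hth(\xi))+\ip{\hth(\xi)-\theta}{\xi'-\xi}.
\end{equation}

Let $\nu$ be a nonzero measure on the closure $\bar\Theta$ such that $M(x)=\int e^{\ip\theta x}\nu(d\theta)$ is finite on $\Omega$. Put
\[
\Pi_x(d\theta)=\frac{e^{\ip\theta x}\nu(d\theta)}{M(x)},\qquad
a(x)=\int\theta\,\Pi_x(d\theta)=\nabla\log M(x),\qquad r=bM .
\]
If $a$ takes its values in $\Theta$, we call $\delta=\nabla\psi(a)$ a \emph{Laplace rule}. When $\nu$ is carried by $\Theta$, we call $\pi=e^{\psi}\nu$ a mixing measure. In that case $r=\int p_\theta\,\pi(d\theta)$, the posterior is $\Pi_x$, and \eqref{e:three} shows that $\delta$ is the generalized Bayes estimator $\delta_\pi$.

Let $V(x)$ be the covariance matrix of $P_{\hth(x)}$. The Fisher metric and its dual are
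\[
\|u\|_x^2=u'V(x)^{-1}u,\qquad \|\eta\|_{x,*}^2=\eta'V(x)\eta .
\]
We write $\dist$ for the Riemannian distance on $\Omega$, and we set
\[
B_s(x)=\{z:\|z-x\|_x<s\},\qquad t_\theta(x)=\|\theta-\hth(x)\|_{x,*} .
\]
Recurrence of $r$ is defined by \eqref{e:rec}, now with $|DG|=\|\nabla G\|_{x,*}$ and $\En_r(G)=\int|DG|^2r\,dx$.

\subsection{Two conditions on the family}

We assume that, for some $\kappa\ge1$, the following hold.
\begin{enumerate}
\item[(A1)] $|\mE_\theta\ip\eta{X-\mE_\theta X}^3|\le2\kappa\,(\Var_\theta\ip\eta X)^{3/2}$ for all $\theta\in\Theta$ and $\eta\in\R^d$.
\item[(A2)] $\kappa^{-1}\le|V(x)|^{1/2}p_{\hth(x)}(x)\le\kappa$ for all $x\in\Omega$.
\end{enumerate}
The first condition bounds the skewness. The second says that the saddlepoint approximation is correct up to a bounded factor.

\begin{proposition}\label{p:examples}
Conditions {\rm(A1)} and {\rm(A2)} hold in each of the following cases:
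\begin{enumerate}
\item[{\rm(a)}] $b$ is log-concave;
\item[{\rm(b)}] $b$ is continuous, and a group of affine maps of $\Omega$ permutes the distributions $P_\theta$ transitively.
\end{enumerate}
\end{proposition}

\begin{proof}
Both conditions concern only the density of $X$ after standardization to mean zero and identity covariance. In case (b), these densities differ from one another by orthogonal transformations. In case (a) they are isotropic and log-concave. For such densities, the third moments and the value at the origin are bounded above, and the value at the origin is bounded away from zero, by constants depending only on $d$ \cite[Section 5]{LV}.
\end{proof}

The Wishart family falls under (b), with $b(y)=|y|^{(N-m-1)/2}$, natural parameter $-\sigma^{-1}/2$ and mean $N\sigma$. Its entropy loss is $N/2$ times \eqref{e:stein}, and its Fisher metric is $N/2$ times the invariant metric. The two definitions of recurrence therefore agree.

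\subsection{Local geometry}

Put $\rho=1/(2\kappa)$. The letters $c$ and $C$ denote positive constants that do not depend on the points, test functions or indices under consideration. We write $A\asymp B$ for $cB\le A\le CB$.

\begin{lemma}\label{l:geo}
The Fisher metric is complete, and the following hold with constants depending only on $d$, $\kappa$ and $R$.
\begin{enumerate}
\item[{\rm(a)}] If $z\in B_\rho(x)$, then $z\in\Omega$ and $\frac12\|u\|_x\le\|u\|_z\le2\|u\|_x$. Moreover, for every $\theta$,
\begin{equation}\label{e:loc}
p_\theta(x)\asymp|V(x)|^{-1/2}e^{-L(x,\theta)},\qquad
p_\theta(z)\asymp p_\theta(x)\,e^{\ip{\theta-\hth(x)}{z-x}} .
\end{equation}
\item[{\rm(b)}] If $\dist(x,z)\le R$, then $\|u\|_z\asymp\|u\|_x$, and $\|z-x\|_x$, $\|\hth(z)-\hth(x)\|_{x,*}$ and $L(z,\hth(x))$ are at most $C$. Conversely, $L(z,\hth(x))\le R$ implies $\dist(x,z)\le C$.
\item[{\rm(c)}] $L(z,\hth(x))\ge c\min(t,t^2)$, both for $t=\|z-x\|_x$ and for $t=\|\hth(x)-\hth(z)\|_{z,*}$.
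\end{enumerate}
\end{lemma}

\begin{proof}
By (A1), $\kappa^2\psi$ is self-concordant, and by Fatou's lemma $\psi$ tends to infinity at $\partial\Theta$. We use two standard facts \cite[Chapter 2]{NN}. First, $\phi$ has the same two properties on $\Omega$. Second, if $t=\kappa\|z-x\|_x<1$, then $z\in\Omega$ and
\begin{equation}\label{e:dikin}
1-t\le\|u\|_z/\|u\|_x\le(1-t)^{-1},
\end{equation}
and the same is true on $\Theta$ for the norms defined by $\nabla^2\psi$. It follows that the metric is complete and that $x\mapsto\log\|u\|_x$ is $\kappa$-Lipschitz for $\dist$.

Taylor's formula gives $L(z,\hth(x))\asymp\|z-x\|_x^2$ on $B_\rho(x)$. Convexity then gives the first part of (c), and the same argument for $\psi$ gives the second. Since $p_\theta(x)=p_{\hth(x)}(x)e^{-L(x,\theta)}$, the estimates \eqref{e:loc} follow from (A2) and \eqref{e:three}.

For the first part of (b), integrate along a curve of length at most $R+1$. Use $\|d\hth\|_{x,*}=\|dx\|_x$ and $L(z,\hth(x))\le\ip{\hth(z)-\hth(x)}{z-x}$.

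For the converse, let $z\ne x$. The function $s(t)=1/\|z-x\|_{x+t(z-x)}$ is $\kappa$-Lipschitz on $[0,1]$. Hence, for every $t_0\in[0,1]$,
\[
R\ge L(z,\hth(x))=\int_0^1\frac{1-t}{s(t)^2}\,dt\ge\int_0^{1/4}\frac{v\,dv}{(s(t_0)+\kappa v)^2}.
\]
The last integral diverges as $s(t_0)\to0$. So $s\ge c$, and the segment from $x$ to $z$ has length at most $1/c$.
\end{proof}

\subsection{A criterion for recurrence}

\begin{lemma}\label{l:crit}
Suppose that smooth functions $G_j\ge0$ in $L^2(r\,dx)$ satisfy $G_j\ge c$ on a fixed open ball $U$, and that $\En_r(G_j)\to0$. Then $r$ is recurrent.
\end{lemma}

\begin{proof}
Replace $G_j$ by $\min(G_j/c,1)$. By completeness there are compactly supported cutoffs $\chi_k$, equal to one on balls of radius $k$, with $|D\chi_k|\le1/k$. Since $G_j\in L^2(r\,dx)$, multiplication by $\chi_k$ for large $k$ lets us assume that $G_j$ is Lipschitz with compact support.

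By \eqref{e:loc}, $r$ is locally bounded above and away from zero. As $1-G_j$ vanishes on $U$, the Euclidean Poincar\'e inequality gives $1-G_j\to0$ locally in $L^2$. For fixed $k$, the function $G_j+\chi_k(1-G_j)$ equals one wherever $\chi_k$ does, and its energy tends to zero. A diagonal sequence satisfies \eqref{e:rec}.
\end{proof}

\section{Main result}\label{s:main}

\begin{theorem}\label{t:wishart}
Let $m\ge1$ and $N>m-1$. An estimator $\delta$ of $\sigma$ with bounded risk under Stein's loss is admissible if and only if
\[
\delta(y)=\{Ny^{-1}-2\nabla\log r(y)\}^{-1}\quad\text{almost everywhere}
\]
for a recurrent Wishart mixture $r$.
\end{theorem}

By Proposition \ref{p:examples}, this is a case of the next theorem.

\begin{theorem}\label{t:main}
Let the exponential family satisfy {\rm(A1)} and {\rm(A2)}, and let $\delta$ have bounded risk under entropy loss. The following are equivalent.
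\begin{enumerate}
\item[{\rm(i)}] $\delta$ is admissible.
\item[{\rm(ii)}] $\delta=\delta_\pi$ for a mixing measure $\pi$ whose mixture $r$ is recurrent.
\item[{\rm(iii)}] $\delta=\delta_\pi$ for a mixing measure $\pi$ such that, for every compact $F\subset\Theta$,
\[
\inf\Bigl\{\int\Var_{\Pi_x}(g)\,r(x)\,dx:\ g\in L^2(\pi),\ g\ge1_F\Bigr\}=0 .
\]
\end{enumerate}
\end{theorem}

Some comments are in order. Condition (iii) is Eaton's variational form of recurrence for the Markov chain that alternately samples $x$ from $P_\theta$ and $\theta$ from $\Pi_x$. Eaton \cite{Eaton} introduced it as a sufficient condition in problems with quadratic loss. Here it is also necessary.

For the normal location family, the equivalence of (i) and (ii) is the bounded risk case of Brown's theorem \cite{Brown71}. Theorem \ref{t:main} also applies to the following problems.
\begin{itemize}
\item Joint estimation of a normal mean and covariance matrix from at least $m+1$ observations, by Proposition \ref{p:examples}(b).
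\item Simultaneous estimation of several gamma scales or covariance matrices, again by (b).
\item Covariance estimation with $N\ge m+1$ when $\sigma^{-1}$ lies in a given linear subspace, as in any Gaussian graphical model. The sufficient statistic is the projection of $Y$ onto that subspace, and its base measure is log-concave by Pr\'ekopa's theorem \cite{Prekopa}.
\end{itemize}
In every family satisfying (A1) and (A2) the minimax risk is finite (Remark \ref{r:finite}), so all minimax estimators are covered.

The proof has three preparatory steps. A Laplace rule with bounded risk stays within a bounded Fisher distance of the observation. Any competitor can be replaced by a Laplace rule. Finally, a Poincar\'e inequality turns a test function $G$ on the sample space into the test function $g(\theta)=\mE_\theta G(X)$ on the parameter space. Admissibility then follows by a variant of Blyth's method \cite{Blyth}. In the other direction, we bound the energy of $(r_j/r)^{1/2}$ by an excess Bayes risk, where the $r_j$ are finite mixtures.

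\begin{remark}
We make no claim about estimators with unbounded risk, singular Wishart distributions, discrete families or other losses. When $r$ is not recurrent, the proof shows that a better estimator exists but does not give it in closed form.
\end{remark}

\section{Applications to covariance estimation}\label{s:app}

\subsection{Stein's estimator and the eigenvalue diffusion}

Write $y=ke^sk'$, where $k\in K$, $e^s=\diag(l_1,\dots,l_m)$ with $l_i=e^{s_i}$, and $s=s(y)$ lies in $W=\{s_1\ge\dots\ge s_m\}$. In these coordinates \cite{Muirhead},
\[
d_*y=J(s)\,ds\,dk,\qquad J(s)=c\prod_{i<j}\sinh\frac{s_i-s_j}2 ,
\]
where $dk$ is normalized Haar measure. Also $|DG|\ge|\nabla_sG|$, with equality when $G$ is $K$-invariant.

An orthogonally equivariant estimator has the form $k\diag(l_i/\gamma_i(s))k'$. Suppose that it equals $\delta_\pi$. By \eqref{e:bayes}, $r(kyk')/r(y)$ does not depend on $y$, and it equals one at the identity. So $r$ is $K$-invariant. With $\bar r(s)=r(e^s)J(s)$, formula \eqref{e:bayes} becomes
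\begin{equation}\label{e:haff}
2\,\frac{\partial\log\bar r}{\partial s_i}=\alpha_i-\gamma_i,\qquad
\alpha_i=N+\sum_{j\ne i}\frac{l_i+l_j}{l_i-l_j}.
\end{equation}
This is Haff's form of the Bayes rule \cite{Haff91}, and the $\alpha_i$ are the divisors proposed by Stein \cite{Stein75}. The drift of the eigenvalue diffusion is therefore the discrepancy from Stein's divisors. This gives a test that can be applied without knowing whether an estimator is Bayes.

\begin{corollary}\label{c:test}
Let $\delta$ be orthogonally equivariant with bounded risk. Suppose that, for some $\varepsilon>0$,
\[
\sum_is_i\{\gamma_i(s)-\alpha_i(s)\}\le2(m-2)-\varepsilon
\]
for all sufficiently large $s$ in some nonempty open cone contained in $W$. Then $\delta$ is inadmissible.
\end{corollary}

\begin{proof}
If $\delta$ is admissible, then \eqref{e:haff} holds with $r$ recurrent. Integrating \eqref{e:haff} along rays gives $t^{m-1}\bar r(tu)\ge ct^{1+\varepsilon/2}$ for $t\ge t_0$, uniformly for $u$ in a set of unit vectors of positive surface measure. Let $G$ have compact support and equal one on $\{|s|\le t_0\}$. By the Cauchy--Schwarz inequality,
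\[
\int_{t_0}^\infty\{\partial_tG(ke^{tu}k')\}^2\,t^{m-1}\bar r(tu)\,dt\ge c .
\]
Integration over $u$ and $k$ gives $\En_r(G)\ge c$, a contradiction.
\end{proof}

\subsection{The reference prior}

Let $q>0$ be a permutation-invariant measurable function on $\R^m$ with
\begin{equation}\label{e:moderate}
q(s+z)\le C(1+|z|)^Cq(s)\qquad\text{for all }s,z .
\end{equation}
Let $\pi_q$ be the image of $q(s)\,ds\,dk$ under $(s,k)\mapsto ke^sk'$. We call $q$ recurrent if \eqref{e:rec} holds on $\R^m$ for the energy $\int|\nabla\varphi|^2q\,ds$.

\begin{corollary}\label{c:prior}
The measure $\pi_q$ is a mixing measure, and $\delta_{\pi_q}$ has bounded risk. This estimator is admissible if and only if $q$ is recurrent.
\end{corollary}

\begin{proof}
Let $Q$ be the joint measure of $(\sigma,Y)$, and let $\zeta$ be the largest absolute value of a log-eigenvalue of $\sigma^{-1}Y$. Given $\sigma$, the law of $\zeta$ does not depend on $\sigma$, has all moments and charges $[0,1/2]$. The Courant--Fischer theorem gives $|s(Y)-s(\sigma)|_\infty\le\zeta$. For $s\in W$ put $E_s=\{y:|s(y)-s|_\infty\le1\}$. By \eqref{e:moderate},
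\begin{equation}\label{e:cell}
Q(Y\in E_s)\ge cq(s),\qquad\int_{\{Y\in E_s\}}(1+\zeta)\,dQ\le Cq(s).
\end{equation}
Hence $r$ is finite almost everywhere. It is finite everywhere because $|y|^{-N/2}r(y)$ is decreasing in the Loewner order.

Fix $y$. By \eqref{e:cell} there is $y_0\in E_{s(y)-(2,\dots,2)}$ with $\mE(\zeta\mid y_0)\le C$. By invariance we may give $y_0$ the same ordered eigenvectors as $y$, so that $e^{-3}y\preceq y_0\preceq e^{-1}y$. The posterior at $y$ is the posterior at $y_0$ reweighted by $\exp\{-\tr\sigma^{-1}(y-y_0)/2\}$. This weight is at most $\exp\{-\tr(\sigma^{-1}y)/4\}$. With probability at least $1/2$ under the posterior at $y_0$, we have $cy\preceq\sigma\preceq Cy$, and there the weight is at least $c$. Consequently
\[
cy^{-1}\preceq\mE(\sigma^{-1}\mid y)\preceq Cy^{-1}.
\]
This bounds the risk, and by \eqref{e:bayes} it also bounds $|D\log r|$.

The first part of the proof now gives $q(s)\asymp Q(Y\in E_s)\asymp r(e^s)\prod_{i<j}\cosh\{(s_i-s_j)/2\}$. That is,
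\[
\bar r(s)\asymp q(s)\prod_{i<j}\tanh\frac{s_i-s_j}2 .
\]
If the functions $\varphi_j$ show that $q$ is recurrent, then $G_j(y)=\varphi_j(s(y))$ show that $r$ is recurrent.

Conversely, suppose that the $G_j$ satisfy \eqref{e:rec}. Put $s^0=(m,m-1,\dots,1)$, define $\varphi_j(s)=\int_KG_j(ke^{s+s^0}k')\,dk$ on $W$, and extend $\varphi_j$ by symmetry. Since $\bar r(s+s^0)\asymp q(s)$ on $W$, we have $\int|\nabla\varphi_j|^2q\,ds\le C\En_r(G_j)$. Theorem \ref{t:wishart} completes the proof.
\end{proof}

The weight $q(s)=(1+|s|)^{-\alpha}$ is recurrent exactly when $\alpha\ge m-2$. Indeed, a logarithmic cutoff proves recurrence whenever balls of radius $t\ge1$ have mass $O(t^2)$, and integration along rays disproves it when $\alpha<m-2$.

The case $\alpha=0$ is the reference prior $|\sigma|^{-1}\prod_{i<j}(\lambda_i-\lambda_j)^{-1}d\sigma$ of Yang and Berger \cite{YB}, where the $\lambda_i$ are the ordered eigenvalues of $\sigma$. Therefore \emph{the Yang--Berger estimator under Stein's loss is admissible if and only if $m\le2$}.

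For $m\ge3$, multiply the reference prior by
\[
\Bigl\{1+\sum_i\Bigl(\log\lambda_i-\frac1m\log|\sigma|\Bigr)^2\Bigr\}^{-(m-2)/2}.
\]
The resulting $q$ satisfies \eqref{e:moderate} and gives mass $O(t^2)$ to balls of radius $t$. Its Bayes estimator is thus admissible, has bounded risk, and is equivariant under both rotations and scalar multiplication.

\subsection{Changes of units}

\begin{corollary}\label{c:units}
Let $m\ge3$. If $\delta$ has bounded risk and $\delta(hyh)=h\delta(y)h$ for all positive diagonal matrices $h$, then $\delta$ is inadmissible.
\end{corollary}

\begin{proof}
Suppose that $\delta=\delta_\pi$. By \eqref{e:bayes}, $r(e^sye^s)/r(y)$ does not depend on $y$, so it equals $e^{\ip vs}$ for some $v\in\R^m$. Write $y=e^s\varrho e^s$ with $\varrho$ a correlation matrix. By invariance, $d_*y=ds\,\lambda(d\varrho)$ for some measure $\lambda$.

Restrict $\varrho$ to a compact set of positive measure, and restrict $s$ to the half-space $\ip vs\ge0$. There $r\ge c$ and $|\nabla_sG|\le C|DG|$. A compactly supported function $f$ with $f(1)=1$ satisfies $\int_1^\infty f'(t)^2t^{m-1}dt\ge m-2$. Integration along rays in the half-space shows that \eqref{e:rec} fails.
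\end{proof}

\section{Proof of admissibility}\label{s:suff}

We prove the three preparatory results and then the implication from (ii) to (i) in Theorem \ref{t:main}.

\subsection{Laplace rules with bounded risk}

\begin{lemma}\label{l:bounded}
Let $\delta$ be a Laplace rule and let $x\in\Omega$. Suppose that the Lebesgue average of $L(\delta(z),\hth(x))$ over $z\in B_\rho(x)$ is at most $R$. Then
\begin{equation}\label{e:bounded}
\dist(\delta(x),x)\le C,\qquad\int t_\theta(x)^2\,\Pi_x(d\theta)\le C,
\end{equation}
where $C$ depends only on $d$, $\kappa$ and $R$. In particular, \eqref{e:bounded} holds uniformly in $x$ if $\delta$ has bounded risk.
\end{lemma}

\begin{proof}
The last assertion follows from the first and \eqref{e:loc} with $\theta=\hth(x)$.

By affine changes of $x$ and $\theta$, assume that $x=0$, $\hth(0)=0$, $V(0)=I$ and $\psi(0)=0$. Then $\psi(\theta)=L(0,\theta)$. By Lemma \ref{l:geo}(b), the compact convex set $K_s=\{\psi\le s\}$ has Euclidean radius bounded in terms of $s$. That lemma and Markov's inequality also give the following fact.
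\begin{enumerate}
\item[$(*)$] For each $\varepsilon>0$ there is $s=s(\varepsilon,R,d,\kappa)$ such that every ball of radius $\varepsilon$ in $B_\rho(0)$ contains a point $z$ with $a(z)\in K_s$.
\end{enumerate}

Let $|z|\le\rho/2$ with $a(z)\ne0$, and put $u=a(z)/|a(z)|$. Apply $(*)$ to the ball of radius $\rho/8$ about $z+\rho u/4$, obtaining a point $z'$. Since $\log M$ is convex,
\[
\rho|a(z)|/8\le\ip{a(z)}{z'-z}\le\ip{a(z')}{z'-z}\le C .
\]
Thus $a$ is bounded and $M(z)\asymp M(0)$ on $B_{\rho/2}(0)$. Evaluating $M$ at points on the coordinate axes, we find $\rho_1\in(0,\rho/2)$ such that
\begin{equation}\label{e:expmom}
\int e^{4\rho_1|\theta|}\,\Pi_0(d\theta)\le C .
\end{equation}
This proves the second bound in \eqref{e:bounded}.

For the first bound, it suffices by Lemma \ref{l:geo}(b) to show that $a(0)\in K_s$ with $s\le C$. Fix a unit vector $u$. Put $v=\Var_{\Pi_0}\ip u\theta$ and
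\[
f(z)=\int\ip u{\theta-a(0)}e^{\ip\theta z}\,\Pi_0(d\theta)=\ip u{a(z)-a(0)}\,\frac{M(z)}{M(0)} .
\]
Then $f(0)=0$ and $\ip{\nabla f(0)}u=v$. By \eqref{e:expmom} and the Cauchy--Schwarz inequality, $|f|\le C\sqrt v$ and $\|\nabla^2f\|\le C$ on $B_{\rho_1}(0)$.

By $(*)$, choose $z_1\in B_{\rho_1}(0)$ with $a(z_1)\in K_{s_1}$, where $s_1\le C$. Lemma \ref{l:geo}(b) and \eqref{e:dikin} for $\psi$ give constants $c_1>0$ and $s_2$ such that $a(z_1)+c_1u\in K_{s_2}$. If $v$ is at most a suitably small constant $v_0$, then $\ip u{a(0)}\le\ip u{a(z_1)+c_1u}$.

If $v>v_0$, Taylor's formula shows that $f\ge0$ on a ball of radius $c$ inside $B_{\rho_1}(0)$. By $(*)$, this ball contains a point $z_2$ with $a(z_2)\in K_{s_3}$, where $s_3\le C$. Then $\ip u{a(0)}\le\ip u{a(z_2)}$.

In both cases $\ip u{a(0)}\le\sup_{\theta\in K_s}\ip u\theta$ with $s=\max(s_2,s_3)$. As $u$ was arbitrary, $a(0)\in K_s$.
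\end{proof}

\subsection{A complete class}

Fix an estimator $\delta$ with bounded risk. Let $\pi$ be a finitely supported mixing measure, with mixture $r_\pi$ and posterior mean $a_\pi$. By \eqref{e:three}, the excess Bayes risk of $\delta$ is
\begin{equation}\label{e:excess}
e(\pi)=\int\{R(\theta,\delta)-R(\theta,\delta_\pi)\}\,\pi(d\theta)=\int L(\delta(x),a_\pi(x))\,r_\pi(x)\,dx\ge0 .
\end{equation}
The next lemma combines classical ideas: the necessary condition of Stein and Farrell \cite{Farrell,Stein55}, and passage to the limit in Laplace transforms \cite{BS,Brown71}. We prove the version that we need.

\begin{lemma}\label{l:class}
Fix $\theta_0\in\Theta$. There is a Laplace rule $\delta^*$ with $R(\cdot,\delta^*)\le R(\cdot,\delta)$, and there are finitely supported measures $\pi_j$ on $\Theta$ with $\pi_j\{\theta_0\}\ge1$, such that
\[
\limsup_je(\pi_j)\le R(\theta_0,\delta)-R(\theta_0,\delta^*).
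\]
\end{lemma}

\begin{proof}
For $\theta$ and $\theta'$ in a compact subset of $\Theta$, Lemma \ref{l:geo}(c) gives $|\xi|\le C\{1+L(\xi,\theta')\}$. Hence
\begin{equation}\label{e:compare}
L(\xi,\theta)\le C\{1+L(\xi,\theta')\}\qquad\text{for all }\xi\in\Omega .
\end{equation}
On a simplex with vertices $\theta_i\in\Theta$ we have $p_\theta\le C\sum_ip_{\theta_i}$. Dominated convergence now shows that $R(\cdot,\delta)$ is continuous.

Let $F_j\ni\theta_0$ be increasing finite sets whose union is dense in $\Theta$. For $\lambda\in[0,\infty)^{F_j}$, let $\pi^\lambda$ be $\lambda$ plus a unit mass at $\theta_0$, and put
\[
\Delta_\theta(\lambda)=R(\theta,\delta)-R(\theta,\delta_{\pi^\lambda}).
\]
This is continuous in $\lambda$, because the posterior mean stays in the convex hull of $F_j$. The optimality of Bayes rules gives
\[
\sum_\theta\Delta_\theta(\lambda)(\lambda'_\theta-\lambda_\theta)\le e(\pi^{\lambda'})-e(\pi^\lambda)\le\sum_\theta\Delta_\theta(\lambda')(\lambda'_\theta-\lambda_\theta).
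\]
So $e(\pi^\lambda)$ is continuously differentiable, with partial derivatives $\Delta_\theta(\lambda)$.

The function $e(\pi^\lambda)+j^{-1}\sum_\theta\lambda_\theta$ attains its minimum, since $e\ge0$. At a minimizer, $\Delta_\theta\ge-1/j$ for every $\theta\in F_j$, with equality when $\lambda_\theta>0$. Let $\pi_j$ be the corresponding measure and $\delta_j$ its Bayes rule. Then
\begin{equation}\label{e:kkt}
R(\cdot,\delta_j)\le R(\cdot,\delta)+1/j\ \text{ on }F_j,\qquad e(\pi_j)\le R(\theta_0,\delta)-R(\theta_0,\delta_j).
\end{equation}

In particular, $R(\theta_0,\delta_j)$ is bounded. By \eqref{e:compare}, Lemma \ref{l:bounded} applies to $\delta_j$ uniformly in $j$ and locally uniformly in $x$. The posterior means $a_j$ therefore map each compact subset of $\Omega$ into a fixed compact subset of $\Theta$.

Normalize $\nu_j\propto e^{-\psi}\pi_j$ so that its Laplace transform $M_j$ equals one at a fixed point. Since $a_j=\nabla\log M_j$, the $M_j$ are locally bounded above and away from zero, uniformly in $j$. Along a subsequence, $\nu_j$ converges vaguely to a measure $\nu$ on $\bar\Theta$. Each $x\in\Omega$ is interior to a simplex in $\Omega$, and the $M_j$ are bounded at its vertices. This makes $(1+|\theta|)e^{\ip\theta x}$ uniformly integrable under the $\nu_j$.

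It follows that $M_j$ and $\nabla M_j$ converge pointwise to the Laplace transform of $\nu$ and its gradient. So $\delta_j$ converges pointwise to a Laplace rule $\delta^*$. Fatou's lemma and \eqref{e:kkt} give the bound on $e(\pi_j)$, and they give $R(\cdot,\delta^*)\le R(\cdot,\delta)$ on $\bigcup_jF_j$. The left side is lower semicontinuous and the right side is continuous, so this inequality holds on all of $\Theta$.
\end{proof}

\subsection{A uniform Poincar\'e inequality}

\begin{proposition}\label{p:poincare}
There is $C=C(d,\kappa)$ such that, for every $\theta\in\Theta$ and every bounded locally Lipschitz function $G$,
\begin{equation}\label{e:poincare}
\mE_\theta\bigl[(1+t_\theta)(G-\mE_\theta G)^2\bigr]\le C\,\mE_\theta|DG|^2 .
\end{equation}
\end{proposition}

\begin{proof}
We chain local inequalities along segments, a standard device (see \cite{HK}), and we control the chains by Chernoff's bound. After translations, assume that $\theta=0$, $\mE_0X=0$ and $\psi(0)=0$. Then $\psi\ge0$ and $L(\cdot,0)=\phi$. Write $P=P_0$.

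\emph{Step 1: a cover.} Put $\varepsilon=\rho/128$. Choose a maximal family of points $x_i$ for which the sets $B_{\varepsilon/5}(x_i)$ are disjoint. By Lemma \ref{l:geo}(a), the sets $U_i=B_\varepsilon(x_i)$ cover $\Omega$. A comparison of volumes shows that the sets $B_\rho(x_i)$ have bounded overlap.

Call $i$ and $j$ neighbors if $U_i$ meets $U_j$. For neighbors, the norms at $x_i$ and $x_j$ agree within a factor of $4$, and $x_i-x_j$ has length at most $5\varepsilon$ in either norm. Therefore
\begin{equation}\label{e:nested}
B_{2\varepsilon}(x_i)\subset B_{16\varepsilon}(x_j)\subset B_\rho(x_i).
\end{equation}
Let $G_i$ be the $P$-average of $G$ over $B_{16\varepsilon}(x_i)$, and put
\[
o_i=\int_{B_\rho(x_i)}|DG|\,dP,\qquad m_i=P(B_{2\varepsilon}(x_i)).
\]

A log-concave measure $\mu$ on a Euclidean convex set of diameter $\ell$ satisfies $\inf_{h\in\R}\int|G-h|\,d\mu\le C\ell\int|\nabla G|\,d\mu$. This is the functional form of the isoperimetric inequality in \cite{LS}. By \eqref{e:loc}, the density of $P$ on $B_\rho(x_i)$ is within a constant factor of a log-linear function. Using the Euclidean norm $\|\cdot\|_{x_i}$, we obtain numbers $h_i$ with $\int_{B_\rho(x_i)}|G-h_i|\,dP\le Co_i$. By \eqref{e:nested}, for neighbors $i$ and $j$,
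\begin{equation}\label{e:local}
\int_{U_i}|G-G_i|\,dP\le Co_i,\qquad|G_i-G_j|\le Co_i/m_i .
\end{equation}

\emph{Step 2: shadows.} Let $S_i$ be the set of $z\in\Omega$ for which the segment $[0,z]$ meets $U_i$. We claim that
\begin{equation}\label{e:shadow}
P(S_i)\le Cm_i .
\end{equation}
Put $\eta=\hth(x_i)$, $t=\|\eta\|_{x_i,*}$ and $h=\ip\eta{x_i}-\varepsilon t$. Then $\ip\eta z\ge h$ on $U_i$. If $h>0$, the same inequality holds on $S_i$, and Chernoff's bound gives
\[
P(S_i)\le e^{\psi(\eta)-h}=e^{-\phi(x_i)+\varepsilon t}.
\]
If $h\le0$, this bound is trivial because $\psi\ge0$. On the other hand, $-\ip\eta{z-x_i}\ge\varepsilon t$ on a fixed fraction of $B_{2\varepsilon}(x_i)$. So \eqref{e:loc} gives $m_i\ge ce^{-\phi(x_i)+\varepsilon t}$, which proves \eqref{e:shadow}.

\emph{Step 3: the unweighted inequality.} Fix $i_0$ with $0\in U_{i_0}$. For each $z$, the sets $U_i$ that meet $[0,z]$ contain a chain of distinct neighbors leading from $U_{i_0}$ to a set containing $z$. By \eqref{e:local},
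\[
|G(z)-G_{i_0}|\le\sum_i1_{U_i}(z)|G(z)-G_i|+C\sum_i1_{S_i}(z)\,o_i/m_i .
\]
Integrate, using \eqref{e:local}, \eqref{e:shadow} and bounded overlap. For every locally Lipschitz $G$, bounded or not, this gives
\begin{equation}\label{e:l1}
\int|G-G_{i_0}|\,dP\le C\int|DG|\,dP .
\end{equation}
The same holds with a median $h$ of $G$ in place of $G_{i_0}$, since medians minimize the left side. Following Cheeger and Maz'ya, apply that version to $(G-h)_+^2$ and $(G-h)_-^2$, both of which have median zero. The Cauchy--Schwarz inequality then yields $\Var_PG\le C\int|DG|^2dP$.

\emph{Step 4: the weight.} Let $\eta$ and $t$ be as in Step 2. Choose $u$ with $\|u\|_{x_i}=1$ and $\ip\eta u=t$. Let $\chi$ be a smooth cutoff supported in $B_\rho(x_i)$, equal to one on $U_i$, with $|\partial_u\chi|\le C$. For locally Lipschitz $f$, integration by parts gives
\[
t\int\chi f^2e^{-\ip\eta z}dz=\int\partial_u(\chi f^2)\,e^{-\ip\eta z}dz\le C\int_{B_\rho(x_i)}(f^2+|Df|^2)\,e^{-\ip\eta z}dz .
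\]
On $U_i$ we have $t_0(z)\le C(1+t)$. Use \eqref{e:loc} and sum over $i$ to obtain
\begin{equation}\label{e:weight}
\int t_0f^2\,dP\le C\int(f^2+|Df|^2)\,dP .
\end{equation}
Taking $f=G-\mE_0G$ and applying Step 3 proves \eqref{e:poincare}.
\end{proof}

\begin{remark}\label{r:finite}
The choice $f=1$ in \eqref{e:weight} gives $\mE_\theta t_\theta\le C$. The function $G=L(\cdot,\theta)$ has $|DG|=t_\theta$, and $G_{i_0}\le C$ by Lemma \ref{l:geo}(b). So \eqref{e:l1} shows that the estimator $X$ has bounded risk.
\end{remark}

\subsection{Proof that (ii) implies (i)}

Let $\delta=\delta_\pi$ have bounded risk, with $r$ recurrent. Suppose that $R(\cdot,\delta')\le R(\cdot,\delta)$. Lemma \ref{l:class}, applied to $\delta'$, gives a Laplace rule $\delta^*$ with $R(\cdot,\delta^*)\le R(\cdot,\delta')$. It suffices to show that $\delta^*=\delta$.

By Lemma \ref{l:bounded}, both $\delta(x)$ and $\delta^*(x)$ lie within a bounded distance of $x$. Hence $\beta(x)=\|\delta^*(x)-\delta(x)\|_x$ is bounded. Parts (b) and (c) of Lemma \ref{l:geo} give
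\[
c\beta^2\le L(\delta^*,a)\le\ip{\hth(\delta^*)-a}{\delta^*-\delta}\le C\beta ,
\]
where $a=\hth(\delta)$. Put $\ell(x,\theta)=L(\delta^*(x),\theta)-L(\delta(x),\theta)$. By \eqref{e:three},
\begin{equation}\label{e:ell}
\int\ell\,d\Pi_x\ge c\beta(x)^2,\qquad|\ell(x,\theta)|\le C\beta(x)\{1+t_\theta(x)\}.
\end{equation}

Let $Q(d\theta,dx)=\pi(d\theta)p_\theta(x)\,dx=\Pi_x(d\theta)r(x)\,dx$. Take a compactly supported Lipschitz function $G$ and set $g(\theta)=\mE_\theta G$. Integrating \eqref{e:poincare} against $\pi$ gives
\begin{equation}\label{e:key}
\int(1+t_\theta(x))\{g(\theta)-G(x)\}^2\,dQ\le C\,\En_r(G).
\end{equation}
Now $\int g^2d\pi\le\int G^2r\,dx<\infty$, and both risks are bounded. So $g^2\ell$ is $Q$-integrable, and
\[
0\ge\int g^2\ell\,dQ=\int G^2\ell\,dQ+2\int G(g-G)\ell\,dQ+\int(g-G)^2\ell\,dQ .
\]

Put $I=\int G^2\beta^2r\,dx<\infty$. By \eqref{e:ell}, the first term on the right is at least $cI$. By \eqref{e:ell} and \eqref{e:key}, the third is at most $C\En_r(G)$ in absolute value. The Cauchy--Schwarz inequality, \eqref{e:key} and the posterior moment bound in \eqref{e:bounded} show that the second is at most $C\{I\En_r(G)\}^{1/2}$ in absolute value. Therefore
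\[
\int G^2\beta^2r\,dx\le C\,\En_r(G).
\]
Taking $G=G_j$ from \eqref{e:rec} gives $\beta=0$ almost everywhere. \qed

\section{Proof of recurrence}\label{s:nec}

Let $\delta$ be admissible with bounded risk, and apply Lemma \ref{l:class}. By admissibility, $\delta^*$ and $\delta$ have the same risk. They agree almost everywhere, since otherwise their average would be strictly better. So we may take $\delta$ to be a Laplace rule, with associated $\nu$, $a$ and $r$, and we have $e(\pi_j)\to0$. Let $r_j$ and $a_j$ be the mixture and posterior mean of $\pi_j$.

\subsection{Energy and excess risk}

\begin{lemma}\label{l:energy}
The functions $G_j=(r_j/r)^{1/2}$ satisfy $\En_r(G_j)\le Ce(\pi_j)$.
\end{lemma}

\begin{proof}
Put $\tau(x)=\|a_j(x)-a(x)\|_{x,*}$. Since $\nabla\log(r_j/r)=a_j-a$, we have $4\En_r(G_j)=\int\tau^2r_j\,dx$. By \eqref{e:excess} and Lemmas \ref{l:geo} and \ref{l:bounded},
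\[
e(\pi_j)\ge c\int\min(1,\tau^2)\,r_j\,dx .
\]
It is therefore enough to find a constant $\tau_0$ such that
\begin{equation}\label{e:tail}
\int_{\{\tau\ge\tau_0\}}\tau^2r_j\,dx\le C\int_{\{\tau\ge1\}}r_j\,dx .
\end{equation}

Fix $x$ with $\tau(x)\ge\tau_0$. Put $v=a_j(x)-\hth(x)$ and $s=\|v\|_{x,*}$. Lemma \ref{l:bounded} gives $|s-\tau(x)|\le C$. Choose $u$ with $\|u\|_x=1$ and $\ip vu=s$, and let
\[
B'=\{z:\|z-x-\rho u/2\|_x<\rho/4\}\subset B_\rho(x).
\]
For $z\in B'$ we have $\ip v{z-x}\ge\rho s/4$. By \eqref{e:loc} and Jensen's inequality for the posterior of $\pi_j$ at $x$,
\[
r_j(z)\ge c\,r_j(x)e^{\ip v{z-x}}\ge c\,r_j(x)e^{\rho s/4}\ge c\,\tau(x)^2r_j(x).
\]
Since $a_j$ is the gradient of a convex function, $\ip{a_j(z)-\hth(x)}{z-x}\ge\rho s/4$. Hence $\|a_j(z)-\hth(x)\|_{x,*}\ge s/4$. Also $\|a(z)-\hth(x)\|_{x,*}\le C$, by Lemmas \ref{l:bounded} and \ref{l:geo}(b). So $\tau(z)\ge1$ on $B'$, provided that $\tau_0$ is large enough.

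Averaging over $B'$ gives
\[
\tau(x)^2r_j(x)\le C|V(x)|^{-1/2}\int_{B_\rho(x)}1_{\{\tau(z)\ge1\}}r_j(z)\,dz .
\]
If $z\in B_\rho(x)$, then $\|x-z\|_z<2\rho$ and $|V(x)|\asymp|V(z)|$. For fixed $z$, the integral of $|V(x)|^{-1/2}$ over such $x$ is therefore bounded. Integration over $x$ proves \eqref{e:tail}.
\end{proof}

The $G_j$ are smooth, since the factor $b$ cancels in $r_j/r$. They belong to $L^2(r\,dx)$, since $\pi_j$ is finite. They satisfy $G_j^2\ge p_{\theta_0}/r$, which is a fixed positive continuous function. Lemmas \ref{l:energy} and \ref{l:crit} now show that $r$ is recurrent.

\subsection{No mass on the boundary}

It remains to show that the Laplace rule $\delta$ comes from a mixing measure. Put $b_\theta(x)=e^{\ip\theta x}b(x)$. For $\theta\in\Theta$ and compactly supported Lipschitz $G$, Proposition \ref{p:poincare} gives
\[
\int G^2b_\theta\,dx-e^{-\psi(\theta)}\Bigl(\int Gb_\theta\,dx\Bigr)^2\le C\int|DG|^2b_\theta\,dx .
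\]
Let $\theta$ tend to a point of $\partial\Theta$. Then $\psi(\theta)\to\infty$, while the three integrals converge. Thus
\[
\int G^2b_\theta\,dx\le C\int|DG|^2b_\theta\,dx\qquad\text{for every }\theta\in\partial\Theta .
\]
Integrating over $\partial\Theta$ against $\nu$, we obtain
\[
\int G^2r_\partial\,dx\le C\,\En_r(G),\qquad\text{where } r_\partial=\int_{\partial\Theta}b_\theta\,\nu(d\theta)\le r .
\]
Recurrence forces $r_\partial=0$, that is, $\nu(\partial\Theta)=0$. Hence $\delta=\delta_\pi$ with $\pi=e^\psi\nu$. This proves that (i) implies (ii).

\subsection{Eaton's condition}

Assume (ii), take $G_j$ as in \eqref{e:rec}, and put $g_j(\theta)=\mE_\theta G_j$. Then $g_j\in L^2(\pi)$. For compact $F\subset\Theta$, the family $\{P_\theta:\theta\in F\}$ is tight in $\Omega$, so $2g_j\ge1_F$ for large $j$. By \eqref{e:key},
\[
\int\Var_{\Pi_x}(g_j)\,r\,dx\le\int(g_j-G_j)^2\,dQ\le C\,\En_r(G_j)\to0 .
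\]
This is (iii).

Conversely, assume (iii) and choose a compact $F$ with $\pi(F)>0$. For $g\in L^2(\pi)$ with $g\ge1_F$, put $G(x)=\int g\,d\Pi_x$. Then $\int G^2r\,dx\le\int g^2d\pi<\infty$. The function $GM$ is the Laplace transform of $g\nu$. Being finite almost everywhere, it is finite and smooth on $\Omega$. Moreover $G(x)\ge\Pi_x(F)$, which is a fixed positive continuous function of $x$.

Finally, $\nabla G(x)=\Cov_{\Pi_x}(g,\theta)$. The moment bound in \eqref{e:bounded} therefore gives $|DG|^2\le C\Var_{\Pi_x}(g)$. By (iii), the energy $\En_r(G)$ can be made arbitrarily small, and Lemma \ref{l:crit} yields (ii). This completes the proofs of Theorems \ref{t:main} and \ref{t:wishart}. \qed

\begin{thebibliography}{99}

\bibitem{BS} Berger, J. O. and Srinivasan, C. (1978). Generalized Bayes estimators in multivariate problems. \emph{Ann. Statist.} \textbf{6} 783--801.

\bibitem{Blyth} Blyth, C. R. (1951). On minimax statistical decision procedures and their admissibility. \emph{Ann. Math. Statist.} \textbf{22} 22--42.

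\bibitem{Brown71} Brown, L. D. (1971). Admissible estimators, recurrent diffusions, and insoluble boundary value problems. \emph{Ann. Math. Statist.} \textbf{42} 855--903.

\bibitem{Brown79} Brown, L. D. (1979). A heuristic method for determining admissibility of estimators---with applications. \emph{Ann. Statist.} \textbf{7} 960--994.

\bibitem{Brown86} Brown, L. D. (1986). \emph{Fundamentals of Statistical Exponential Families}. IMS, Hayward, CA.

\bibitem{BH} Brown, L. D. and Hwang, J. T. (1982). A unified admissibility proof. In \emph{Statistical Decision Theory and Related Topics III} \textbf{1} 205--230. Academic Press, New York.

\bibitem{DS} Dey, D. K. and Srinivasan, C. (1985). Estimation of a covariance matrix under Stein's loss. \emph{Ann. Statist.} \textbf{13} 1581--1591.

\bibitem{Eaton} Eaton, M. L. (1992). A statistical diptych: Admissible inferences---recurrence of symmetric Markov chains. \emph{Ann. Statist.} \textbf{20} 1147--1179.

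\bibitem{Farrell} Farrell, R. H. (1968). On a necessary and sufficient condition for admissibility of estimators when strictly convex loss is used. \emph{Ann. Math. Statist.} \textbf{39} 23--28.

\bibitem{Grig} Grigor'yan, A. (2006). Heat kernels on weighted manifolds and applications. \emph{Contemp. Math.} \textbf{398} 93--191.

\bibitem{Haff80} Haff, L. R. (1980). Empirical Bayes estimation of the multivariate normal covariance matrix. \emph{Ann. Statist.} \textbf{8} 586--597.

\bibitem{Haff91} Haff, L. R. (1991). The variational form of certain Bayes estimators. \emph{Ann. Statist.} \textbf{19} 1163--1190.

\bibitem{HKKR} Haff, L. R., Kim, P. T., Koo, J.-Y. and Richards, D. St. P. (2011). Minimax estimation for mixtures of Wishart distributions. \emph{Ann. Statist.} \textbf{39} 3417--3440.

\bibitem{HK} Haj{\l}asz, P. and Koskela, P. (2000). Sobolev met Poincar\'e. \emph{Mem. Amer. Math. Soc.} \textbf{145}, no.~688.

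\bibitem{Hartigan} Hartigan, J. A. (2010). Asymptotic admissibility of priors and elliptic differential equations. arXiv:1003.1170.

\bibitem{JS} James, W. and Stein, C. (1961). Estimation with quadratic loss. In \emph{Proc. Fourth Berkeley Sympos. Math. Statist. Probab.} \textbf{1} 361--379. Univ. California Press, Berkeley.

\bibitem{J84} Johnstone, I. M. (1984). Admissibility, difference equations and recurrence in estimating a Poisson mean. \emph{Ann. Statist.} \textbf{12} 1173--1198.

\bibitem{J86} Johnstone, I. M. (1986). Admissible estimation, Dirichlet principles and recurrence of birth-death chains on $\mathbb Z_+^p$. \emph{Probab. Theory Related Fields} \textbf{71} 231--269.

\bibitem{J19} Johnstone, I. M. (2019). Larry Brown's work on admissibility. \emph{Statist. Sci.} \textbf{34} 657--668.

\bibitem{Komaki06} Komaki, F. (2006). Shrinkage priors for Bayesian prediction. \emph{Ann. Statist.} \textbf{34} 808--819.

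\bibitem{Komaki26} Komaki, F. (2026). Bayesian prediction in Gamma models: Admissibility and infinitesimal prediction. arXiv:2606.18700.

\bibitem{LS} Lov\'asz, L. and Simonovits, M. (1993). Random walks in a convex body and an improved volume algorithm. \emph{Random Structures Algorithms} \textbf{4} 359--412.

\bibitem{LV} Lov\'asz, L. and Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} \textbf{30} 307--358.

\bibitem{MS} Maruyama, Y. and Strawderman, W. E. (2021). A review of Brown 1971 (in)admissibility results under scale mixtures of Gaussian priors. arXiv:2110.01945.

\bibitem{Muirhead} Muirhead, R. J. (1982). \emph{Aspects of Multivariate Statistical Theory}. Wiley, New York.

\bibitem{NN} Nesterov, Y. and Nemirovskii, A. (1994). \emph{Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, Philadelphia.

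\bibitem{Prekopa} Pr\'ekopa, A. (1973). On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} \textbf{34} 335--343.

\bibitem{Roshka} Roshka, O. (2026). Beyond Brown's radial tests: Admissibility, parabolicity, and a doubling-Poincar\'e prior that neither test decides. arXiv:2610.34309.

\bibitem{Stein55} Stein, C. (1955). A necessary and sufficient condition for admissibility. \emph{Ann. Math. Statist.} \textbf{26} 518--522.

\bibitem{Stein75} Stein, C. (1975). Estimation of a covariance matrix. Rietz lecture, Annual Meeting of the IMS, Atlanta, GA.

\bibitem{TM23} Takanashi, K. and McAlinn, K. (2023). Inadmissibility and transience. arXiv:2310.17891.

\bibitem{TM26} Takanashi, K. and McAlinn, K. (2026). An entropy-energy identity for predictive Kullback--Leibler regret in infinitely divisible location models. arXiv:2605.27253.

\bibitem{Takemura} Takemura, A. (1984). An orthogonally invariant minimax estimator of the covariance matrix of a multivariate normal population. \emph{Tsukuba J. Math.} \textbf{8} 367--376.

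\bibitem{YB} Yang, R. and Berger, J. O. (1994). Estimation of a covariance matrix using the reference prior. \emph{Ann. Statist.} \textbf{22} 1195--1211.

\end{thebibliography}
\end{document}
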